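\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\en}[1]{[\![#1]\!]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}

\title{Sharp Lifshitz tail of the Anderson Hamiltonian\\ with two-dimensional white noise}
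\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We expand the left tail of the integrated density of states of the Anderson Hamiltonian with two-dimensional white noise to all orders, with an explicit leading constant. Previously, only its logarithmic asymptotics had been proved. We also show that the integrated density of states is analytic and strictly convex, so that the expansion passes to the density of states. As applications, the mean of the parabolic Anderson model is infinite at the critical time, and the lowest eigenvalues in a large box have Poisson statistics.

\medskip\noindent
\emph{MSC 2020} - 60H25, 35J10, 60F10, 60G70, 82B44.
\end{abstract}
\tableofcontents

\section{Introduction}

{\bfseries Background.}
Let $\xi$ be white noise on $\R^2$. The \emph{Anderson Hamiltonian} $-\frac12\Delta-\xi$ models a quantum particle in uncorrelated disorder, and it has to be defined by renormalization. Let $p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ and $\xi_\delta=p_{\delta/2}*\xi$. As $\delta\to0$, the Dirichlet eigenvalues of
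\begin{equation}\label{eq:H}
-\tfrac12\Delta-\xi_\delta+\tfrac1{2\pi}\log\delta^{-1}
\end{equation}
on a square $U$ converge in probability to limits $\lambda_1(U)\le\lambda_2(U)\le\cdots$. See Allez and Chouk \cite{AC}, Labb\'e \cite{Lab} and Chouk and van Zuijlen \cite{CvZ}.

Set $Q_L=(-\frac L2,\frac L2)^2$. Matsuda \cite{M} proved that $L^{-2}\sum_n\delta_{\lambda_n(Q_L)}$ has a deterministic vague limit. Its distribution function $N$ is the \emph{integrated density of states} (IDS). The main theorem of \cite{M} also gives the \emph{Lifshitz tail}
\begin{equation}\label{eq:log}
\log N(\lambda)=-\kappa^{-1}|\lambda|+o(|\lambda|),\qquad\lambda\to-\infty,
\end{equation}
where $\kappa$ is the smallest constant for which $\|f\|_4^4\le\kappa\|f\|_2^2\|\nabla f\|_2^2$ on $H^1(\R^2)$.

Later, Hsu and Labb\'e \cite{HsL} estimated the tails of the lowest eigenvalues in dimensions $d\le3$. Matsuda and van Zuijlen \cite{MvZ} constructed the IDS for a large class of singular potentials and deduced the analogue of \eqref{eq:log} for $d=3$. These tail estimates are again on the logarithmic scale, so in the plane a factor $e^{o(|\lambda|)}$ remains undetermined. To our knowledge, finer results for white noise have been proved only for $d=1$: see Fukushima and Nakao \cite{FN} for the IDS, Cambronero, Rider and Ram\'irez \cite{CRR} for the lowest eigenvalue, and Dumaz and Labb\'e \cite{DL} for Poisson statistics.

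Physicists have computed the missing factor by formal expansions around an optimal potential. This goes back to Zittartz and Langer \cite{ZL} and Cardy \cite{Car}, and the renormalized model was treated by Br\'ezin and Parisi \cite{BP}. Yaida \cite{Y} compares the derivations.

\medskip\noindent
{\bfseries Main result.}
We prove an asymptotic formula of the predicted form and continue it to all orders. Let $\phi\in H^1(\R^2)$ be the positive radial solution of $-\Delta\phi+\phi=\phi^3$. The operator $K=\phi(1-\Delta)^{-1}\phi$ on $L^2(\R^2)$ is Hilbert--Schmidt. As we recall in Section~\ref{sec:AH}, its eigenvalues satisfy
\begin{equation}\label{eq:mu}
\mu_0=1,\qquad\mu_1=\mu_2=\tfrac13>\mu_3\ge\mu_4\ge\cdots>0.
\end{equation}
We define
\begin{equation}\label{eq:const}
D=e^{-5/3}\prod_{j\ge3}e^{-\mu_j}\sqrt{\frac{1-\mu_j}{1-3\mu_j}},
\qquad
A=\frac{\sqrt\kappa}{8\pi^{3/2}}\,\|\nabla(\phi^2)\|_2^2\,D.
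\end{equation}
The product converges because $\sum\mu_j^2<\infty$. With $\gamma$ denoting Euler's constant, we parametrize large negative energies by
\begin{equation}\label{eq:m}
\lambda(m)=-m+\frac{\log m+\gamma}{2\pi},\qquad m\ge1.
\end{equation}

\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}[(i)]
\item The IDS $N$ is strictly convex and extends holomorphically to $\{|\operatorname{Im}\lambda|<\frac14\}$. The density of states $N'$ increases from $0$ to $\frac1{2\pi}$.
\item There are real numbers $\alpha_1,\alpha_2,\dots$ such that, for every $n\ge0$, as $m\to\infty$,
\begin{equation}\label{eq:main}
N(\lambda(m))=A\,m^{3/2}e^{-m/\kappa}\Big(1+\sum_{k=1}^n\frac{\alpha_k}{m^k}+O(m^{-n-1})\Big).
\end{equation}
This expansion can be differentiated once, term by term.
\end{enumerate}
In particular, set $\beta=\frac32-\frac1{2\pi\kappa}$ and $A_*=Ae^{-\gamma/(2\pi\kappa)}$. Then, as $\lambda\to-\infty$,
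\begin{equation}\label{eq:sharp}
N(\lambda)=A_*|\lambda|^\beta e^{-|\lambda|/\kappa}\Big(1+O\Big(\frac{\log|\lambda|}{|\lambda|}\Big)\Big),
\qquad N'(\lambda)\sim\kappa^{-1}N(\lambda).
\end{equation}
\end{theorem}

A Gaussian test function gives $\kappa\ge\frac1{2\pi}$, so $\beta\ge\frac12$. Numerically, $\beta\approx0.569$.

For the first application, let $u$ solve the renormalized \emph{parabolic Anderson model} $\partial_tu=\frac12\Delta u+\xi u$ on $\R^2$ with $u(0,\cdot)=\delta_0$. It is shown in \cite{M} that $\E[u(t,0)]$ is finite before the time $\kappa^{-1}$ and infinite after it, and the critical time is left open. Let also $\zeta$ be the centered self-intersection local time of a planar Brownian bridge $(\mathsf b_s)_{s\in[0,1]}$ from $0$ to $0$:
\[
\zeta=\lim_{\delta\to0}\iint_{0\le s\le s'\le1}\big\{p_\delta(\mathsf b_{s'}-\mathsf b_s)-\E p_\delta(\mathsf b_{s'}-\mathsf b_s)\big\}\,ds\,ds'.
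\]
Its logarithmic tail was found in \cite{M}, following the work of Bass and Chen \cite{BC} on Brownian motion.

\begin{corollary}\label{cor:pam}
We have $\E[u(\kappa^{-1},0)]=\infty$. Moreover,
\begin{align*}
\E[u(t,0)]&\sim\kappa^{-1}A_*\Gamma(\beta+1)\,(\kappa^{-1}-t)^{-\beta-1}&&\text{as }t\uparrow\kappa^{-1},\\
\P(\zeta\ge x)&\sim2\pi A_*\kappa^{\frac12-\beta}\,x^\beta e^{-x/\kappa}&&\text{as }x\to\infty.
\end{align*}
\end{corollary}

\begin{corollary}\label{cor:poisson}
Set $\Lambda_L=\kappa\{2\log L+\beta\log(2\kappa\log L)+\log A_*\}$. As $L\to\infty$, the points $\kappa^{-1}(\lambda_n(Q_L)+\Lambda_L)$, $n\ge1$, converge in law to a Poisson point process with intensity $e^xdx$, and
\[
\P\big(\lambda_1(Q_L)>-\Lambda_L+\kappa x\big)\to\exp(-e^x),\qquad x\in\R.
\]
\end{corollary}

A Poisson limit of this kind was conjectured in \cite[Conjecture 1.1]{HsL}. Our centering is dictated by \eqref{eq:sharp}, and we do not claim that its lower-order terms match those proposed there.

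Let us outline the proofs. Part (i) of Theorem~\ref{thm:main} comes from recognizing a $1$-stable law in Matsuda's formula for the Laplace transform of $N$. For part (ii), we rescale to a weak noise $\e\xi$, as in \cite{CvZ,HsL}. We describe the operator through the exponential transform of Hairer and Labb\'e \cite{HaL}, applied to quadratic forms as in \cite{MvZ}. We then carry out Laplace's method around the translates of the optimal potential $\phi^2$, in a box whose volume diverges. There are three steps.
\begin{enumerate}[(1)]
\item Gaussian isoperimetry and the stability theorem of Carlen, Frank and Lieb \cite{CFL} show that a low eigenvalue essentially forces $\e\xi$ to be close to a translate of $\phi^2$. Isoperimetry is applied to an enhanced noise in a similar way by Friz and Oberhauser \cite{FO}.
\item We select the translate by inserting normalized likelihood ratios. This device is due to Siegmund and Yakir \cite{SY}.
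\item Given the noise orthogonal to that translate, we compute to all orders the amplitude at which a low eigenvalue appears, and we integrate over the amplitude.
\end{enumerate}
For Laplace's method in a singular equation with a single nondegenerate minimizer, see Friz and Klose \cite{FK}.

\begin{remark}
Without the exponential factors, the product in \eqref{eq:const} is the formal fluctuation determinant of \cite{ZL,Y}, which diverges in two dimensions. Renormalization produces both these factors and the logarithm in \eqref{eq:m}. The logarithm lowers the power $\frac32$ of \cite{Car} to $\beta$. Our proof expresses the $\alpha_k$ as Gaussian expectations, which we do not evaluate. We do not treat dimension three.
\end{remark}

\medskip\noindent
{\bfseries Structure of the paper.}
Section~\ref{sec:AH} sets up the operator and collects the results that we quote. Section~\ref{sec:laplace} contains the weak noise expansion. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:ids}. The proofs of two Gaussian lemmas are postponed to Appendix~\ref{sec:gauss}.

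\medskip\noindent
{\bfseries Notation.}
\begin{itemize}
\item $\#(U,\lambda)$ is the number of $n$ with $\lambda_n(U)\le\lambda$.
\item $\|\cdot\|$ is the norm of $L^2(\R^2)$, $\|v\|_{H^1}^2=\|\nabla v\|^2+\|v\|^2$, and $\langle x\rangle=(1+|x|^2)^{1/2}$.
\item $G=(1-\Delta)^{-1}$. We also write $G(x)$ for its kernel, which belongs to $L^2$.
\item $V=\phi^2$, $V_x=V(\cdot-x)$, $a=\|V\|$, $\sigma=\|\partial_1V\|$ and $\cL=1-\Delta-V$.
\item Constants $c,C>0$ are deterministic and may change from line to line. They may depend on the order of an expansion, but not on $\e$ or $R$. The symbol $O(\e^\infty)$ means $O(\e^n)$ for every $n$.
\end{itemize}

\section{Anderson Hamiltonian and optimal potential}\label{sec:AH}

We use the following results of Matsuda.

\begin{proposition}[{\cite[Section 4]{M}}]\label{prop:M}\leavevmode
\begin{enumerate}[(i)]
\item Along a sequence $L\to\infty$, almost surely $L^{-2}\sum_n\delta_{\lambda_n(Q_L)}\to N(d\lambda)$ vaguely.
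\item $N(\lambda)\ge L^{-2}\E[\#(Q_L,\lambda)]$ for all $L>0$ and $\lambda\in\R$.
\item $\int e^{-t\lambda}N(d\lambda)=\frac1{2\pi t}\,t^{t/2\pi}\,\E[e^{t\zeta}]<\infty$ for $0<t<\kappa^{-1}$.
\item $\E[u(t,0)]\ge\int e^{-t\lambda}N(d\lambda)$ for all $t>0$, with equality if $t<\kappa^{-1}$.
\end{enumerate}
\end{proposition}

The next lemma is the usual Dirichlet bracketing and IMS localization.

\begin{lemma}\label{lem:bracket}
If $U_1,\dots,U_k$ are disjoint squares in $U$, then $\#(U,\lambda)\ge\sum_i\#(U_i,\lambda)$. Furthermore, for $0<l\le L/2$,
\begin{equation}\label{eq:IMS}
N(\lambda)\le(L-l)^{-2}\,\E[\#(Q_L,\lambda+Cl^{-2})].
\end{equation}
\end{lemma}
\begin{proof}
For the operator \eqref{eq:H}, the $n$th eigenvalue on $U$ is at most the $n$th eigenvalue of the direct sum over the $U_i$. Letting $\delta\to0$ gives the first claim.

Choose $\psi_z\in C_c^\infty(z+Q_L)$, $z\in(L-l)\Z^2$, with $\sum\psi_z^2=1$ and $\sum|\nabla\psi_z|^2\le Cl^{-2}$. The map $v\mapsto(\psi_zv)_z$ is an $L^2$-isometry, and $\sum\|\nabla(\psi_zv)\|^2\le\|\nabla v\|^2+Cl^{-2}\|v\|^2$. Consider the direct sum over those squares $z+Q_L$ that meet $Q_{L'}$. By min-max, its $n$th eigenvalue is at most $Cl^{-2}$ plus the $n$th eigenvalue on $Q_{L'}$. This persists as $\delta\to0$, so
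\[
\#(Q_{L'},\lambda+l^{-2})\le\sum_z\#(z+Q_L,\lambda+Cl^{-2}).
\]
By Proposition~\ref{prop:M}(i), $N(\lambda)\le\liminf (L')^{-2}\#(Q_{L'},\lambda+l^{-2})$ almost surely along a sequence $L'\to\infty$. Fatou's lemma and stationarity give \eqref{eq:IMS}.
\end{proof}

We now describe the operator pathwise. Fix a nonnegative $\chi\in C_c^\infty(Q_2)$ whose translates $\chi_z=\chi(\cdot-z)$ satisfy $\sum_{z\in\Z^2}\chi_z^3=1$. Set
\begin{equation}\label{eq:b}
b_\delta=\int G\,p_\delta=\frac1{4\pi}\int_0^\infty\frac{e^{-\delta s/2}}{1+s}\,ds=\frac{\log(2/\delta)-\gamma}{4\pi}+o(1).
\end{equation}

\begin{definition}
For $R\ge1$, let
\[
\en{X,Y}_R=\sup_{z\in\Z^2}\frac{\|\chi_zX\|_{C^{3/4}}+\|\chi_zY\|_{H^{-1/2}}^{1/2}}{1+|z|/R}.
\]
For a tempered distribution $\omega$, put $\omega_\delta=p_{\delta/2}*\omega$, $X_\delta=G\omega_\delta$ and $Y_\delta=|\nabla X_\delta|^2-b_\delta$. Given a sequence of $\delta$'s tending to $0$, let $\Omega$ be the set of $\omega$ for which there is a pair $(X,Y)$ with $\en{X,Y}_1<\infty$ and $\en{X_\delta-X,Y_\delta-Y}_1\to0$ along that sequence. For $\omega\in\Omega$ we write $\en\omega_R=\en{X,Y}_R$.
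\end{definition}

Note that $\en\omega_1\le\en\omega_R$, and that $-\omega$ corresponds to $(-X,Y)$. We fix the sequence by the next lemma, which is proved in Appendix~\ref{sec:gauss}.

\begin{lemma}\label{lem:noise}
For $\omega=\xi$, the pair $(X_\delta,Y_\delta)$ converges in probability in the above sense as $\delta\to0$. Hence $\P(\xi\in\Omega)=1$ for a suitable sequence. The set $\Omega$ is invariant under translations and under addition of $L^2$ functions. For $\omega\in\Omega$, $R\ge1$, $|x|\le2R$, $h\in L^2$, Schwartz functions $f$ and $s\ge1$,
\begin{align}
\en{\omega(\cdot+x)+h}_R&\le C(\en\omega_R+\|h\|),\label{eq:shift}\\
|\ip\omega{f(\cdot-x)}|&\le C_f\en\omega_R,\label{eq:pair}\\
\P(\en\xi_R>s)&\le CR^2e^{-cs^2}.\label{eq:tail}
\end{align}
\end{lemma}

Recall that $C^{3/4}$ functions are multipliers of $H^{1/2}(\R^2)$, and that
\begin{equation}\label{eq:sob}
\|vw\|_{H^s}\le C\|v\|_{H^{s_1}}\|w\|_{H^{s_2}}\qquad\text{if }0\le s\le\min(s_1,s_2),\ s<s_1+s_2-1.
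\end{equation}
Writing $\ip Y{fvw}=\sum_z\ip{\chi_zY}{f\,(\chi_zv)(\chi_zw)}$, we obtain
\begin{equation}\label{eq:prod}
|\ip Y{fvw}|\le C\sum_z\|\chi_zY\|_{H^{-1/2}}\|f\|_{C^{3/4}(z+Q_4)}\|\chi_zv\|_{H^{7/8}}\|\chi_zw\|_{H^{7/8}}.
\end{equation}
We will combine this with $\sum_z\|\chi_zv\|_{H^1}^2\le C\|v\|_{H^1}^2$.

\begin{definition}
For $\omega\in\Omega$, $h\in L^2$, $\e>0$ and compactly supported $v,w\in H^1$, set
\[
\cB_\e^{\omega,h}(v,w)=\int e^{2\e X}\{\nabla v\cdot\nabla w+(1-h-\e X)vw\}-\e^2\ip Y{e^{2\e X}vw}.
\]
For a square $U$, let $\cN_\e(U;\omega,h)$ be the largest dimension of a subspace of $H_0^1(U)$ on which $\cB_\e^{\omega,h}(v,v)\le0$. We abbreviate $\cN_\e(U;\omega)=\cN_\e(U;\omega,0)$.
\end{definition}

This number is nondecreasing in $U$, and $\cN_\e(U;\omega)=\cN_\e(U-x;\omega(\cdot+x))$.

\begin{lemma}\label{lem:form}\leavevmode
\begin{enumerate}[(i)]
\item $\cN_\e(U;\omega+h/\e)=\cN_\e(U;\omega,h)$.
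\item If $\e=\sqrt{2/m}$ and $R=\sqrt{2m}\,L$, then $\#(Q_L,\lambda(m))$ has the same law as $\cN_\e(Q_R;\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:sob}, \eqref{eq:prod} and interpolation, $\cB_\e^{\omega,h}$ is bounded on $H_0^1(U)$ and becomes coercive after adding a multiple of $\|v\|^2$. So the min-max values of $\cB_\e^{\omega,h}(v,v)/\int e^{2\e X}v^2$ form a discrete spectrum and depend continuously on $(X,Y,h)$. Exactly $\cN_\e(U;\omega,h)$ of them are nonpositive.

Replace $(X,Y)$ by $(X_\delta,Y_\delta)$. Since $-\Delta X_\delta=\omega_\delta-X_\delta$, integration by parts turns the form into
\begin{equation}\label{eq:conj}
\big\langle e^{\e X_\delta}v,\,(1-\Delta-h-\e\omega_\delta+\e^2b_\delta)\,e^{\e X_\delta}w\big\rangle.
\end{equation}
The min-max values are therefore the limits of the Dirichlet eigenvalues of $1-\Delta-h_\delta-\e\omega_\delta+\e^2b_\delta$. This operator depends on $(\omega,h)$ only through $h+\e\omega$, which proves (i).

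For (ii), change variables to $y=\sqrt{2m}\,x$. The operator \eqref{eq:H} on $Q_L$ becomes, in law,
\[
m\,(1-\Delta-\e\xi_{2m\delta}+\e^2b_{2m\delta})+\big(-m+\tfrac1{2\pi}\log\delta^{-1}-2b_{2m\delta}\big)
\]
on $Q_R$. By \eqref{eq:b}, the last bracket tends to $\lambda(m)$.
\end{proof}

Finally, we collect facts about $\phi$. It is unique \cite{Kw}, it is a Schwartz function, and $a^2=2\|\phi\|^2=4/\kappa$ \cite{W}. The operator $1-\Delta-3V$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1\phi$ and $\partial_2\phi$ \cite[Section 2]{CGNT}. Thus $G^{1/2}VG^{1/2}$ has one eigenvalue above $\frac13$, and $\frac13$ is a double eigenvalue. The positive operator $K$ has the same eigenvalues, and $KV=V$. This gives \eqref{eq:mu}. We choose an orthonormal eigenbasis $(e_j)_{j\ge0}$ of $K$ with
\[
e_0=V/a,\qquad e_1=\partial_1V/\sigma,\qquad e_2=\partial_2V/\sigma.
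\]
The top eigenvector of $G^{1/2}VG^{1/2}$ is $G^{1/2}\phi^3$, so
\begin{equation}\label{eq:gap}
\ip v{\cL v}\ge\tfrac23\|v\|_{H^1}^2\qquad\text{if }\ip v{\phi^3}=0.
\end{equation}
Let $\Pi$ be the orthogonal projection onto $e_0^\perp$, and define the symmetric operator
\[
\cR=G+G\phi\,(1-K)^{-1}\Pi\,\phi G.
\]
Like $G$, it satisfies $\|\langle x\rangle^j\cR f\|_{H^1}\le C_j\|\langle x\rangle^jf\|_{H^{-1}}$ for $j\ge0$. From $\cL G=1-VG$, $\cL G\phi=\phi(1-K)$ and $G(\phi^3)=\phi$ we get
\begin{equation}\label{eq:inverse}
\cL\cR f=f-a^{-2}\ip f\phi\phi^3,\qquad\cR\cL v=v-a^{-2}\ip v{\phi^3}\phi.
\end{equation}

\begin{lemma}\label{lem:stab}
Let $h\in L^2$, and suppose that $\|v\|_{H^1}^2\le\int hv^2$ for some nonzero $v\in H^1$. Then $\|h\|\ge a$. If also $\|h\|\le a+s$ with $s>0$ small enough, then $\|h-V_x\|\le C\sqrt s$ for some $x\in\R^2$.
\end{lemma}
\begin{proof}
For square integrable potentials in the plane, \cite[Theorems 2.1 and 2.2]{CFL} state that
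\[
-a^2\inf\operatorname{spec}(-\Delta-h)\le\|h_+\|^2-c\inf_{b>0,\,x}\|h_+-b^2V(b(\cdot-x))\|^2.
\]
The left side is at least $a^2$, so $\|h\|\ge a$. If $\|h\|\le a+s$, then $\|h_-\|^2$ and the infimum on the right are both at most $Cs$. Hence $\|h-b^2V(b(\cdot-x))\|\le C\sqrt s$ for some $b$ and $x$. As $\|b^2V(b\,\cdot)\|=ba$, we have $|b-1|\le C\sqrt s$, and we may replace $b$ by $1$.
\end{proof}

\section{Laplace's method for weak noise}\label{sec:laplace}

Throughout this section $\e$ is small, and
\begin{equation}\label{eq:scales}
\ell=(\log\e)^2,\qquad r=e^\ell,\qquad R\in[r^2,r^4].
\end{equation}
These scales are chosen so that $1/r$, $R^2e^{-c\ell^2}$ and $R^2e^{-1/\e}$ are all $O(\e^\infty)$. We write $\en\cdot=\en\cdot_R$ and $\cN=\cN_\e(Q_R;\xi)$.

\begin{theorem}\label{thm:weak}
There are real numbers $\alpha_k'$ such that, for every $n$ and uniformly in $R\in[r^2,r^4]$, each of $\P(\cN\ge1)$ and $\E[\cN]$ equals
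\[
R^2\,\frac{\sigma^2D}{(2\pi)^{3/2}a\,\e}\,e^{-a^2/2\e^2}\Big(1+\sum_{k=1}^n\alpha_k'\e^{2k}+O(\e^{2n+2})\Big).
\]
\end{theorem}

The proof is given after five lemmas. The first one locates the noise near a translate of $V/\e$.

\begin{lemma}\label{lem:loc}
There is an event $\mathcal G$ with $\E[\cN;\mathcal G^c]=O(\e^\infty)e^{-a^2/2\e^2}$ and the following property. On $\mathcal G\cap\{\cN\ge1\}$ we have $\cN=1$, and $\e\en{\xi-V_{x_0}/\e}\le C\sqrt{\e\ell}$ for some $x_0\in Q_R$.
\end{lemma}
\begin{proof}
By \eqref{eq:tail}, the set $\Omega_\ell=\{\omega\in\Omega:\en\omega\le\ell\}$ has probability at least $\frac12$. Let $\rho=\inf\{\|k\|:\xi-k\in\Omega_\ell\}$, which is universally measurable. Borell's isoperimetric inequality \cite{Bo} gives $\P(\rho>s)\le e^{-s^2/2}$ for $s\ge0$. Set $\mathcal G=\{\rho\le a/\e+1\}$.

Write $\xi=\omega+h/\e$ with $\omega\in\Omega_\ell$ and $\|h\|\le\e(\rho+1)$, and let $X=G\omega$. By \eqref{eq:prod}, for $v\in H_0^1(Q_R)$,
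\[
\cB_\e^{\omega,h}(v,v)\ge(1-C\e\ell)\Big(\|v\|_{H^1}^2-\int\tilde hv^2\Big),
\qquad\tilde h=\frac{e^{2\e X}h\one_{Q_R}}{1-C\e\ell}.
\]
Here $\|\tilde h-h\one_{Q_R}\|\le C\e\ell\|h\|$. By Lemma~\ref{lem:form}(i), $\cN$ is at most the number of eigenvalues of $G^{1/2}\tilde hG^{1/2}$ in $[1,\infty)$. For any $f\in L^2$,
\begin{equation}\label{eq:HS}
\|G^{1/2}fG^{1/2}\|_{\mathrm{HS}}^2=\iint f(x)G(x-y)^2f(y)\,dx\,dy\le C\|f\|^2.
\end{equation}
Hence $\cN\le C\e^2(\rho+1)^2$, and $\E[\cN;\mathcal G^c]\le Ce^{-(a/\e+1)^2/2}$. This is the first claim.

On $\mathcal G\cap\{\cN\ge1\}$ we have $\|h\|\le a+2\e$ and $\|\tilde h\|\le a+C\e\ell$. Lemma~\ref{lem:stab} gives $\|\tilde h\|\ge a$ and a point $x_0$ with $\|\tilde h-V_{x_0}\|\le C\sqrt{\e\ell}$. This point lies in $Q_R$, since otherwise $\|V_{x_0}\one_{Q_R^c}\|^2\ge a^2/2$. By \eqref{eq:HS}, the second eigenvalue of $G^{1/2}\tilde hG^{1/2}$ is $\frac13+o(1)$, so $\cN=1$.

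Finally, $\|h\one_{Q_R}\|\ge a-C\e\ell$ implies $\|h\one_{Q_R^c}\|^2\le C\e\ell$. Thus $\|h-V_{x_0}\|\le C\sqrt{\e\ell}$, and we apply \eqref{eq:shift} to $\xi-V_{x_0}/\e=\omega+(h-V_{x_0})/\e$.
\end{proof}

\begin{definition}
For $x\in\R^2$, define $t_x\in\R$ and $\eta_x\in\Omega$ by
\[
\xi(\cdot+x)=\e^{-1}(1+t_x)V+\eta_x,\qquad\ip{\eta_x}V=0.
\]
With $F(y)=\e^{-1}\ip\xi{V_y}$, set
\[
E_x=\{|t_x|\le\e^{1/3},\ \e\en{\eta_x}\le\e^{1/3}\},
\qquad
W_x=\frac{e^{F(x)}}{\int_{|y-x|<1}e^{F(y)}dy}.
\]
\end{definition}

The law of $(t_x,\eta_x,W_x)$ does not depend on $x$. Since $t_x=\e a^{-2}\ip{\xi-V_x/\e}{V_x}$, the bounds \eqref{eq:shift} and \eqref{eq:pair} give
\begin{equation}\label{eq:equiv}
c\,\e\en{\xi-V_x/\e}\le|t_x|+\e\en{\eta_x}\le C\e\en{\xi-V_x/\e},\qquad x\in Q_{2R}.
\end{equation}

\begin{lemma}\label{lem:weight}
The integral $\int_{Q_{R+2}}\one_{E_x}W_x\,dx$ is at most $1+O(\e^\infty)$. On $\mathcal G\cap\{\cN\ge1\}$ it is at least $1-O(\e^\infty)$. Both errors are deterministic.
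\end{lemma}
\begin{proof}
Suppose that $x\in Q_{R+2}$ satisfies $\e\en{\xi-V_x/\e}\le s$, where $\e^{1/2}\le s\le\e^{1/4}$. For $y\in Q_{2R}$ put $d=\min(|y-x|,1)$. Applying \eqref{eq:pair} to $V$ and $\nabla V$, we get
\[
\e^2\{F(y)-F(x)\}=-\tfrac12\|V_y-V_x\|^2+O(sd),\qquad cd\le\|V_y-V_x\|\le Cd.
\]
So there is a constant $C_1$ such that $F(y)-F(x)\le-s^2/\e^2\le-1/\e$ when $|y-x|\ge C_1s$. Also, $F(y)-F(x)\ge-C$ when $|y-x|\le\e^2$. Let $Z=\int_{Q_{2R}}e^F$. As $R^2\e^{-4}e^{-1/\e}=O(\e^\infty)$, we conclude that
\begin{equation}\label{eq:conc}
\int_{|y-x|<C_1s}e^{F(y)}dy=(1-O(\e^\infty))Z.
\end{equation}

By \eqref{eq:equiv}, this applies on $E_x$ with $s=\e^{1/4}$. Hence $W_x=(1+O(\e^\infty))e^{F(x)}/Z$ on $E_x$, and the upper bound follows. On $\mathcal G\cap\{\cN\ge1\}$, use \eqref{eq:conc} at the point $x_0$ of Lemma~\ref{lem:loc}, with $s=C\sqrt{\e\ell}$. By \eqref{eq:shift} and \eqref{eq:equiv}, $E_x$ occurs for all $x$ with $|x-x_0|<C_1s$. This gives the lower bound.
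\end{proof}

We next find the value of $t_x$ at which a nonpositive eigenvalue appears.

\begin{lemma}\label{lem:threshold}
There are measurable functions $T_2,T_3,\dots$ on $\{\eta\in\Omega:\ip\eta V=0\}$, independent of $\e$ and $R$, with
\begin{equation}\label{eq:Tk}
|T_k(\eta)|\le C_k\en\eta_1^k,\qquad T_k(-\eta)=(-1)^kT_k(\eta),
\end{equation}
and with the following property. Fix $n\ge2$, suppose that $\tau=\e\en\eta\le\e^{1/3}$, and set
\[
T=\sum_{k=2}^n\e^kT_k(\eta),\qquad\vartheta=C_*(\tau^{n+1}+r^{-1}),
\]
where $C_*$ is a large constant depending on $n$. Then, for small $\e$,
\begin{align*}
\cN_\e(Q_r;\eta+\e^{-1}(1+t)V)&\ge1\quad\text{if }t\ge T+\vartheta,\\
\cN_\e(Q_{4R};\eta+\e^{-1}(1+t)V)&=0\quad\text{if }t\le T-\vartheta.
\end{align*}
\end{lemma}
\begin{proof}
Let $(X,Y)$ be the pair associated with $\eta$. By Lemma~\ref{lem:form}(i), we have to study the form $\cB_t=\cB-t\cM$, where $\cB=\cB_\e^{\eta,V}$ and $\cM(v,w)=\int e^{2\e X}Vvw$.

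Let $B_k$ and $M_k$ be the operators given by the coefficients of $\e^k$ in $\cB$ and $\cM$. Then $B_0=\cL$ and $M_0=V$. Replacing $\eta$ by $-\eta$ multiplies $B_k$ and $M_k$ by $(-1)^k$. Taylor's formula for $e^{2\e X}$ in the algebra $C^{3/4}$ and \eqref{eq:prod} give, for $j,k\ge0$,
\begin{gather}
\Big|\cB(v,w)-\sum_{i=0}^k\e^i\ip{B_iv}w\Big|\le C\tau^{k+1}\|v\|_{H^1}\|w\|_{H^1},\qquad v,w\in H_0^1(Q_{4R}),\label{eq:taylor}\\
\|\langle x\rangle^jB_kv\|_{H^{-1}}\le C\en\eta_1^k\,\|\langle x\rangle^{j+k}v\|_{H^1}.\label{eq:weighted}
\end{gather}
In \eqref{eq:weighted} there is no restriction on the support of $v$. The same bounds hold for $\cM$ and $M_k$.

We solve $\cB_t(w,\cdot)=0$ as a formal power series. Put $w_0=\phi$ and, for $k\ge1$,
\begin{equation}\label{eq:rec}
\begin{gathered}
f_k=\sum_{i=1}^kB_iw_{k-i}-\sum_{j=1}^{k-1}\sum_{i=0}^{k-j}T_jM_iw_{k-j-i},\\
T_k=a^{-2}\ip{f_k}\phi,\qquad w_k=-\cR f_k.
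\end{gathered}
\end{equation}
We have $\cL w_0=0$ and, by \eqref{eq:inverse}, $\cL w_k+f_k-T_k\phi^3=0$. This says that all coefficients of the formal series
\begin{equation}\label{eq:formal}
\Big(\sum_{i\ge0}\e^iB_i-\sum_{j\ge1}\e^jT_j\sum_{i\ge0}\e^iM_i\Big)\sum_{k\ge0}\e^kw_k
\end{equation}
vanish. Induction with \eqref{eq:weighted} gives \eqref{eq:Tk} and
\begin{equation}\label{eq:wk}
\|\langle x\rangle^jw_k\|_{H^1}\le C_{j,k}\en\eta_1^k\qquad\text{for all }j,k\ge0.
\end{equation}
Moreover, $T_1=0$. Indeed, \eqref{eq:conj} and $\cL\phi=0$ show that $\ip{B_1\phi}\phi=-\lim\ip{\eta_\delta}V=0$.

Take $\psi\in C_c^\infty(Q_r)$ with $\psi=1$ on $Q_{r/2}$ and $\|\psi\|_{C^1}\le C$. Set $w=\psi\sum_{k=0}^n\e^kw_k$. By \eqref{eq:wk}, $\|w-\phi\|_{H^1}\le C(\tau+r^{-1})$, and hence $\cM(w,w)\ge a^2/2$. We claim that
\begin{equation}\label{eq:residual}
|\cB_T(w,v)|\le C(\tau^{n+1}+r^{-1})\|v\|_{H^1},\qquad v\in H_0^1(Q_{4R}).
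\end{equation}
By \eqref{eq:taylor}, replacing $\cB$ and $\cM$ by their Taylor polynomials of degree $n$ costs $C\tau^{n+1}\|v\|_{H^1}$. By \eqref{eq:weighted} and \eqref{eq:wk}, removing $\psi$ afterwards costs $Cr^{-1}\|v\|_{H^1}$. What remains is the pairing of $v$ with \eqref{eq:formal}, each sum being truncated at $n$. The coefficient of $\e^k$ in this polynomial vanishes for $k\le n$, and has $H^{-1}$ norm at most $C\en\eta_1^k$ for $k>n$. This proves \eqref{eq:residual}.

For large $C_*$, it follows that
\[
\cB_{T+\vartheta}(w,w)\le-a^2\vartheta/4,\qquad\cB_{T-\vartheta}(w,w)\ge a^2\vartheta/4.
\]
Since $\cM\ge0$, the first inequality proves the first assertion. For the second assertion, write $v\in H_0^1(Q_{4R})$ as $v=sw+v'$ with $\ip{v'}{\phi^3}=0$. By \eqref{eq:gap} and \eqref{eq:taylor} with $k=0$, we have $\cB_{T-\vartheta}(v',v')\ge\frac12\|v'\|_{H^1}^2$. Using \eqref{eq:residual} for the cross term, we get
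\[
\cB_{T-\vartheta}(v,v)\ge\tfrac14a^2\vartheta s^2-C\vartheta|s|\,\|v'\|_{H^1}+\tfrac12\|v'\|_{H^1}^2.
\]
Since $\vartheta$ is small, this is positive for $v\ne0$. The same then holds for $\cB_t$ with $t\le T-\vartheta$.
\end{proof}

From now on we write $t=t_0$ and $\eta=\eta_0=\Pi\xi$. These are independent, the law of $\eta$ is symmetric, and $1+t$ is centered Gaussian with variance $\e^2/a^2$. The variables $g_j=\ip\xi{e_j}$, $j\ge1$, are independent standard Gaussians determined by $\eta$. We put $g=(g_1,g_2)$. The next lemma is proved in Appendix~\ref{sec:gauss}.

\begin{lemma}\label{lem:det}
The random variable $q=-a^2T_2(\eta)-\frac12|g|^2$ satisfies, almost surely,
\[
q=-\frac53+\sum_{j\ge3}\Big(\frac{\mu_j}{1-\mu_j}g_j^2-\mu_j\Big).
\]
Moreover, $\E[e^q]=D$, and $\E[e^{pq}]<\infty$ for some $p>1$.
\end{lemma}

\begin{lemma}\label{lem:integral}
Fix $n\ge2$ and set $I^\pm=\E[W_0;E_0\cap\{t\ge T\pm\vartheta\}]$. There are numbers $d_k$, independent of $\e$, $R$ and the sign, such that $d_0=D$, $d_k=0$ for odd $k$, and
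\[
I^\pm=\frac{\sigma^2e^{-a^2/2\e^2}}{(2\pi)^{3/2}a\,\e}\Big(\sum_{k=0}^{n-2}d_k\e^k+O(\e^{n-1}\ell^C)\Big).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: an exact formula.} We have
\begin{equation}\label{eq:F}
F(y)-F(0)=-\frac{1+t}{2\e^2}\|V_y-V\|^2+\frac1\e\ip\eta{V_y}.
\end{equation}
Substitute $y=\e(z-g)/\sigma$. Then \eqref{eq:F} equals $\frac12|g|^2-\frac12|z|^2+\Theta$, where
\[
\Theta=-\frac{(1+t)\|V_y-V\|^2-\sigma^2|y|^2}{2\e^2}+\frac{\ip\eta{V_y}+\sigma g\cdot y}{\e}.
\]
For $|y|\le1$ we have $\|V_y-V\|^2=\sigma^2|y|^2+O(|y|^4)$ and, by \eqref{eq:pair}, $\ip\eta{V_y}=-\sigma g\cdot y+O(\en\eta|y|^2)$. Thus
\begin{equation}\label{eq:Theta}
|\Theta|\le C(|t|+\e\en\eta+|y|^2)\,|z-g|^2.
\end{equation}
The substitution gives
\[
W_0=\frac{\sigma^2}{2\pi\e^2}\,\frac{e^{-|g|^2/2}}J,\qquad
J=\frac1{2\pi}\int_{|z-g|<\sigma/\e}e^{-|z|^2/2+\Theta}dz.
\]
We now integrate over $t$ for fixed $\eta$, setting $t=T+\e^2s/a^2$. The result is
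\begin{equation}\label{eq:exact}
I^\pm=\frac{\sigma^2e^{-a^2/2\e^2}}{(2\pi)^{3/2}a\,\e}\,
\E\Big[e^q\int_{\pm a^2\vartheta/\e^2}^\infty\one_{E_0}\,e^{-s}\,\Psi\,ds\Big],
\end{equation}
where the expectation is over $\eta$ and
\[
\Psi=\frac1J\exp\Big(-a^2\sum_{k=3}^n\e^{k-2}T_k-\frac{a^2t^2}{2\e^2}\Big).
\]

\emph{Step 2: truncation.} Let $\nu=1+\en\eta$. Then $|g|\le C\nu$. By \eqref{eq:shift} and \eqref{eq:pair}, $\en\eta\le C\en\xi$. So \eqref{eq:tail} and $R^2\le e^{8\ell}$ give
\begin{equation}\label{eq:nu}
\P(\nu>x)\le Ce^{-cx^2}\qquad\text{for }x\ge\ell.
\end{equation}
On $E_0$, restricting $J$ to $|z|\le1$ and using \eqref{eq:Theta} yields $J\ge c\exp(-C\e^{1/3}\nu^2)$. Together with \eqref{eq:Tk} and the definition of $\vartheta$, this shows that on $E_0$
\begin{equation}\label{eq:crude}
\Psi\le C\exp(C\e^{1/3}\nu^2),\qquad\vartheta/\e^2\le C\e^{1/3}\nu^2.
\end{equation}
The event $\{\nu>\ell\}$ therefore contributes at most $C\,\E[\exp(q+C\e^{1/3}\nu^2);\nu>\ell]$ to the expectation in \eqref{eq:exact}. This is $O(\e^\infty)$ by H\"older's inequality, Lemma~\ref{lem:det} and \eqref{eq:nu}.

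On $\{\nu\le\ell\}$, \eqref{eq:crude} gives $\one_{E_0}\Psi\le C$. Hence the range $s>\ell$ contributes $O(\e^\infty)$, and moving the lower limit of integration to $0$ costs $O(\e^{n-1}\ell^{n+1})$. We are left with the region
\begin{equation}\label{eq:region}
\nu\le\ell,\qquad0\le s\le\ell.
\end{equation}
In this region $|t|\le C\e^2\ell^2$, so $E_0$ holds.

\emph{Step 3: expansion.} Assume \eqref{eq:region}. By \eqref{eq:F}, the integrand of $J$ is at most $\exp(-c|z-g|^2+C\ell|z-g|)$. So, for a large constant $C_2$, the range $|z|>C_2\ell$ contributes $O(\e^\infty)$ to $J$. For $|z|\le C_2\ell$, Taylor's formula in $y$, \eqref{eq:pair} and \eqref{eq:Tk} give
\[
\Theta=\sum_{k=1}^{n-2}\e^k\Theta_k+O(\e^{n-1}\ell^C).
\]
Each $\Theta_k$ is a fixed polynomial in $z$, $s$ and finitely many of the variables $T_j$ and $\ip\eta{\partial^\alpha V}$. In particular $\Theta_k=O(\ell^C)$.

Expand $e^\Theta$, integrate in $z$, and extend the Gaussian integrals to $\R^2$ at a cost $O(\e^\infty)$. This gives an expansion of $J$ with leading term $1$. The exponent in the definition of $\Psi$ is a polynomial in $\e$ without constant term. Hence
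\[
\Psi=\sum_{k=0}^{n-2}\e^k\Psi_k(\eta,s)+O(\e^{n-1}\ell^C),\qquad\Psi_0=1,
\]
where $\Psi_k$ does not depend on $\e$ or $R$, and $|\Psi_k|\le C(1+\en\eta_1+s)^C$. The variable $\en\eta_1$ has all moments. By H\"older's inequality, we can thus remove the restriction \eqref{eq:region} in each term at a cost $O(\e^\infty)$. We obtain the stated expansion with
\[
d_k=\E\Big[e^q\int_0^\infty e^{-s}\Psi_k(\eta,s)\,ds\Big],\qquad d_0=D.
\]

Finally, by \eqref{eq:Tk}, the substitution $(\e,\eta,z)\mapsto(-\e,-\eta,-z)$ leaves unchanged the expressions for $y$, $t$, $\Theta$ and the exponent in $\Psi$. Hence $\Psi_k(-\eta,s)=(-1)^k\Psi_k(\eta,s)$. Since $q$ is even and $\eta$ is symmetric, $d_k=0$ for odd $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
For every $x$ we have $\cN=\cN_\e(Q_R-x;\eta_x+\e^{-1}(1+t_x)V)$.

If $x\in Q_{R+2}$, then $Q_R-x\subset Q_{4R}$. By Lemma~\ref{lem:threshold}, the event $E_x\cap\{\cN\ge1\}$ then forces $t_x\ge T(\eta_x)-\vartheta(\eta_x)$. Lemma~\ref{lem:weight} and stationarity give
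\[
(1-O(\e^\infty))\,\P(\mathcal G\cap\{\cN\ge1\})\le\int_{Q_{R+2}}\E[W_x;E_x\cap\{\cN\ge1\}]\,dx\le(R+2)^2I^-.
\]
If $x\in Q_{R-2r}$, then $Q_R-x\supset Q_r$. In this case $E_x\cap\{t_x\ge T(\eta_x)+\vartheta(\eta_x)\}$ forces $\cN\ge1$, and so
\[
(1+O(\e^\infty))\,\P(\cN\ge1)\ge\int_{Q_{R-2r}}\E[W_x;E_x\cap\{\cN\ge1\}]\,dx\ge(R-2r)^2I^+.
\]
By Lemma~\ref{lem:loc},
\[
\P(\cN\ge1)\le\E[\cN]\le\P(\mathcal G\cap\{\cN\ge1\})+O(\e^\infty)e^{-a^2/2\e^2}.
\]
Since $r/R=O(\e^\infty)$, both $R^{-2}\P(\cN\ge1)$ and $R^{-2}\E[\cN]$ have the expansion of Lemma~\ref{lem:integral} for every $n$. Asymptotic expansions are unique, so the $d_k$ do not depend on $n$. The theorem follows with $\alpha_k'=d_{2k}/D$.
\end{proof}

\section{Asymptotics of the IDS}\label{sec:ids}

We first prove Theorem~\ref{thm:main}(i) in a more precise form. Let $S$ be a $1$-stable random variable with scale $\frac14$, skewness $1$ and shift $0$, independent of $\zeta$. By \cite[Section 1.2]{ST},
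\begin{equation}\label{eq:landau}
\E[e^{-tS}]=t^{t/2\pi}\quad(t>0),\qquad|\E[e^{ikS}]|=e^{-|k|/4}\quad(k\in\R).
\end{equation}

\begin{theorem}\label{thm:dos}
We have $N(d\lambda)=\frac1{2\pi}\P(S-\zeta\le\lambda)\,d\lambda$. Consequently, Theorem~\ref{thm:main}(i) holds.
\end{theorem}
\begin{proof}
For $0<t<\kappa^{-1}$, Tonelli's theorem, \eqref{eq:landau} and Proposition~\ref{prop:M}(iii) give
\[
\frac1{2\pi}\int e^{-t\lambda}\,\P(S-\zeta\le\lambda)\,d\lambda=\frac{\E[e^{-tS}]\,\E[e^{t\zeta}]}{2\pi t}=\int e^{-t\lambda}N(d\lambda)<\infty.
\]
Two measures whose Laplace transforms are finite and equal on an open interval coincide. This proves the formula.

The characteristic function of $S-\zeta$ is bounded in modulus by $e^{-|k|/4}$. By Fourier inversion, $S-\zeta$ has a density that is holomorphic in $\{|\operatorname{Im}\lambda|<\frac14\}$. This density is $2\pi N''$. Its zeros are isolated, so $N'$ is strictly increasing.
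\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\e=\sqrt{2/m}$, take $r$ from \eqref{eq:scales}, and set $L=r^3/\sqrt{2m}$ and $l=L/r$. Define $m'$ by $\lambda(m')=\lambda(m)+Cl^{-2}$, with the constant of \eqref{eq:IMS}. Proposition~\ref{prop:M}(ii) and Lemma~\ref{lem:bracket} give
\[
L^{-2}\E[\#(Q_L,\lambda(m))]\le N(\lambda(m))\le(1-r^{-1})^{-2}L^{-2}\E[\#(Q_L,\lambda(m'))].
\]
We have $m'-m=O(\e^\infty)$. So Lemma~\ref{lem:form}(ii) and Theorem~\ref{thm:weak} apply to both sides and give the same expansion:
\[
N(\lambda(m))=2m\,\frac{\sigma^2D}{(2\pi)^{3/2}a\,\e}\,e^{-a^2/2\e^2}\Big(1+\sum_{k=1}^n\alpha_k'\e^{2k}+O(\e^{2n+2})\Big).
\]
Inserting $\e^2=2/m$, $a^2=4/\kappa$ and $\sigma^2=\frac12\|\nabla V\|^2$, we obtain \eqref{eq:main} with $\alpha_k=2^k\alpha_k'$.

Let $\Phi_n$ be the right side of \eqref{eq:main} without the error term, viewed as a function of $\lambda$. On $[\lambda-1,\lambda+1]$, both $\Phi_n$ and $\Phi_n''$ are $O(\Phi_0(\lambda))$. By convexity,
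\[
\frac{N(\lambda)-N(\lambda-s)}s\le N'(\lambda)\le\frac{N(\lambda+s)-N(\lambda)}s.
\]
The choice $s=m^{-(n+1)/2}$ gives $N'=\Phi_n'+O(m^{-(n+1)/2})\Phi_0$. As $n$ is arbitrary, $N'$ has the differentiated expansion to all orders.

Finally, \eqref{eq:m} gives $m=|\lambda|+\frac1{2\pi}(\log|\lambda|+\gamma)+O(|\lambda|^{-1}\log|\lambda|)$, and \eqref{eq:sharp} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pam}]
We know that $N'(-x)\sim\kappa^{-1}A_*x^\beta e^{-x/\kappa}$ with $\beta>0$, and that $N'\le\frac1{2\pi}$. Hence $\int e^{-t\lambda}N'(\lambda)\,d\lambda$ is infinite at $t=\kappa^{-1}$. As $t\uparrow\kappa^{-1}$, it is asymptotic to $\kappa^{-1}A_*\int_0^\infty x^\beta e^{-(\kappa^{-1}-t)x}dx$. The claims on $u$ now follow from Proposition~\ref{prop:M}(iv).

Put $H(x)=\P(\zeta\ge x)$ and $h(x)=(1+|x|)^{-\beta}e^{x/\kappa}H(x)$. By Theorem~\ref{thm:dos},
\[
2\pi N'(-x)=\E[H(x+S)]\ge\P(S\le0)H(x).
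\]
Since $\P(S\le0)>0$, the function $h$ is bounded. The same identity shows that, as $x\to\infty$,
\[
\E\Big[h(x+S)\,e^{-S/\kappa}\Big(\frac{1+|x+S|}{1+x}\Big)^\beta\Big]\to\frac{2\pi A_*}\kappa.
\]
The last factor in the expectation tends to $1$ and is at most $(1+|S|)^\beta$. By dominated convergence we may drop it.

We use the Wiener--Pitt theorem \cite[Chapter II]{Ko}. It states that if $f\in L^1(\R)$ has a nowhere vanishing Fourier transform, $h$ is bounded, $h$ or $-h$ is slowly decreasing, and $f*h(x)\to c\int f$ as $x\to\infty$, then $h(x)\to c$. Here $f(-s)$ is $e^{-s/\kappa}$ times the density of $S$. By \eqref{eq:landau} and analytic continuation, its Fourier transform takes the values $z^{z/2\pi}\ne0$ with $\operatorname{Re}z=\kappa^{-1}$, and $\int f=\kappa^{\beta-3/2}$. The function $-h$ is slowly decreasing because $h(x+s)\le e^{s/\kappa}h(x)$ for $x,s\ge0$. Therefore $h(x)\to2\pi A_*\kappa^{1/2-\beta}$.
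\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poisson}]
Write $\lambda^x=-\Lambda_L+\kappa x$. By \eqref{eq:sharp}, $L^2N(\lambda^x)\to e^x$. Define $m$ by $\lambda(m)=-\Lambda_L$, take the corresponding $\e$ and $r$, and set $L_0=r^3/\sqrt{2m}$. Then $L_0\to\infty$ and $\log L_0=O((\log\log L)^2)$, so $L_0=o(L)$.

For fixed $x$, the energy $\lambda^x$ corresponds to a parameter $m+O(1)$. Hence Lemma~\ref{lem:form}(ii) and Theorem~\ref{thm:weak} apply to $Q_{L_0}$ at this energy. Comparing with \eqref{eq:main}, we find
\begin{equation}\label{eq:small}
\P(\lambda_1(Q_{L_0})\le\lambda^x)\sim L_0^2N(\lambda^x)\sim(L_0/L)^2e^x.
\end{equation}

Place $\lfloor L/(L_0+2)\rfloor^2$ translates $U_i$ of $Q_{L_0}$ in $Q_L$, at mutual distance at least $2$. Let $U_i^+$ be the open $1$-neighborhood of $U_i$. As $\delta\to0$, the field $\xi_\delta-p_{\delta/2}*(\one_{U_i^+}\xi)$ tends to $0$ uniformly on $U_i$ in probability. So $\lambda_1(U_i)$ depends only on the noise in $U_i^+$, and these eigenvalues are i.i.d.

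Let $Z_L(x)$ be the number of $i$ with $\lambda_1(U_i)\le\lambda^x$. By \eqref{eq:small}, $\E[Z_L(x)]\to e^x$. By the Poisson limit theorem, the finite-dimensional laws of $Z_L$ converge to those of the counting function of a Poisson process with intensity $e^xdx$. By Lemma~\ref{lem:bracket}, the difference $\#(Q_L,\lambda^x)-Z_L(x)$ is a nonnegative integer. By Proposition~\ref{prop:M}(ii), its mean is at most $L^2N(\lambda^x)-\E[Z_L(x)]$, which tends to $0$. Thus $x\mapsto\#(Q_L,\lambda^x)$ has the same finite-dimensional limits as $Z_L$, and both claims follow.
\end{proof}

\appendix
\section{Gaussian computations}\label{sec:gauss}

\begin{proof}[Proof of Lemma \ref{lem:noise}]
Let $\omega=\xi$. The field $X=G\xi$ has spectral density proportional to $\langle k\rangle^{-4}$, which is integrable against $\langle k\rangle^{7/4}$. By dominated convergence, $X-X_\delta$ has variance $o(1)$, and its increments have variance $o(1)|x-y|^{7/4}$. Kolmogorov's criterion gives $\chi X_\delta\to\chi X$ in $L^p(\P;C^{3/4})$ for every $p<\infty$.

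Since $b_\delta=\E[|\nabla X_\delta|^2+X_\delta^2]$, the mean $\E[Y_\delta]=-\E[X_\delta^2]$ converges. By Wick's theorem, the spectral density of $Y_\delta-\E[Y_\delta]$ at $k$ is a constant multiple of
\[
\int\frac{(l\cdot(k-l))^2\,e^{-\delta(|l|^2+|k-l|^2)/2}}{\langle l\rangle^4\langle k-l\rangle^4}\,dl
\le\int\frac{dl}{\langle l\rangle^2\langle k-l\rangle^2}\le C\langle k\rangle^{-3/2}.
\]
This is integrable against $\langle k\rangle^{-1}$. The same computation for differences and dominated convergence show that $\chi Y_\delta$ is Cauchy in $L^2(\P;H^{-1/2})$. For a Hilbert space valued chaos of order at most two, hypercontractivity bounds the $L^p$ norm by $Cp$ times the $L^2$ norm. So the convergence holds in every $L^p$. Summing high moments over $z\in\Z^2$ and using stationarity, we get $\en{X_\delta-X,Y_\delta-Y}_1\to0$ in probability.

The moment bound and Fernique's theorem also give $\E\exp(c\|\chi X\|_{C^{3/4}}^2+c\|\chi Y\|_{H^{-1/2}})<\infty$. Hence, for $s\ge1$,
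\[
\P(\en\xi_R>s)\le C\sum_ze^{-cs^2(1+|z|/R)^2}\le CR^2e^{-cs^2}.
\]

The remaining claims are deterministic. The bound \eqref{eq:pair} follows from $\ip\omega f=\ip X{(1-\Delta)f}$. A translation by $x$ changes the weights $1+|z|/R$ by a factor at most $C(1+|x|/R)$, which settles the statements on translations.

Adding $h\in L^2$ replaces $(X_\delta,Y_\delta)$ by
\[
\big(X_\delta+Gh_\delta,\ Y_\delta+2\nabla X_\delta\cdot\nabla Gh_\delta+|\nabla Gh_\delta|^2\big).
\]
By Sobolev embedding, $\|Gh\|_{C^{3/4}}\le C\|h\|$ and $\||\nabla Gh|^2\|\le C\|h\|^2$. By duality and \eqref{eq:sob} with $(s,s_1,s_2)=(\frac13,\frac12,1)$,
\[
\|\chi_z\nabla X\cdot\nabla Gh\|_{H^{-1/2}}\le C\|\chi_z\nabla X\|_{H^{-1/3}}\|h\|\le C\|X\|_{C^{3/4}(z+Q_4)}\|h\|.
\]
These bounds and their bilinear versions, together with $h_\delta\to h$ in $L^2$, show that $\omega+h\in\Omega$. They also give \eqref{eq:shift}.
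\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:det}]
By \eqref{eq:rec} and $T_1=0$,
\[
-a^2T_2=\ip{B_1\phi}{\cR B_1\phi}-\ip{B_2\phi}\phi.
\]
By \eqref{eq:prod} and the decay of $\phi$, the right side is continuous in the pair $(X,Y)$ associated with $\eta$. So it is the limit of the quantity $q_\delta$ obtained by using $(X_\delta,Y_\delta)$ instead. For this smooth pair, expanding \eqref{eq:conj} with $h=V$ and using $\cL\phi=0$ gives
\begin{align*}
B_1\phi&=\cL(X_\delta\phi)-\eta_\delta\phi,\\
\ip{B_2\phi}\phi&=\ip{X_\delta\phi}{\cL(X_\delta\phi)}-2\ip{\eta_\delta\phi}{X_\delta\phi}+b_\delta\|\phi\|^2.
\end{align*}
Set $\cA=\phi\cR\phi=K+K^2(1-K)^{-1}\Pi$. The second identity in \eqref{eq:inverse} yields
\[
q_\delta=\ip{\eta_\delta}{\cA\eta_\delta}-b_\delta\|\phi\|^2+2a^{-2}\ip{X_\delta}{\phi^4}\ip{\eta_\delta}V.
\]
The last term tends to $0$, because $\ip\eta V=0$.

We have $\cA e_0=e_0$ and $\cA e_j=\frac{\mu_j}{1-\mu_j}e_j$ for $j\ge1$. Let $P_\delta$ be convolution with $p_{\delta/2}$, and set $\cA_\delta=\Pi P_\delta\cA P_\delta\Pi$. Then $\ip{\eta_\delta}{\cA\eta_\delta}=\ip\xi{\cA_\delta\xi}$. We first compute the mean of this variable. Since $\|\phi(\cdot+y)-\phi\|\le C|y|$,
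\begin{align*}
\Tr(P_\delta KP_\delta)&=\iint\phi(x)\phi(x+y)G(y)p_\delta(y)\,dx\,dy\\
&=b_\delta\|\phi\|^2-\frac12\int\|\phi(\cdot+y)-\phi\|^2G(y)p_\delta(y)\,dy=b_\delta\|\phi\|^2+o(1).
\end{align*}
The operator $\cA-K$ is of trace class, and $P_\delta\to1$ strongly. Hence
\[
\Tr\cA_\delta=\Tr(P_\delta\cA P_\delta)-\ip{P_\delta e_0}{\cA P_\delta e_0}
=b_\delta\|\phi\|^2+\sum_{j\ge1}\frac{\mu_j^2}{1-\mu_j}-1+o(1).
\]
Furthermore, $\cA_\delta\to\Pi\cA\Pi$ in Hilbert--Schmidt norm. Therefore
\[
\ip\xi{\cA_\delta\xi}-\Tr\cA_\delta\to\sum_{j\ge1}\frac{\mu_j}{1-\mu_j}(g_j^2-1)\qquad\text{in }L^2(\P).
\]
Combining these limits, we find
\[
-a^2T_2=-1+\sum_{j\ge1}\Big(\frac{\mu_j}{1-\mu_j}g_j^2-\mu_j\Big).
\]
The terms $j=1,2$ add up to $\frac12|g|^2-\frac23$, which proves the formula for $q$.

Since $\mu_3<\frac13$, we can choose $p>1$ with $2p\mu_3<1-\mu_3$. For $j\ge3$,
\[
\E\exp\Big(\frac{p\mu_j}{1-\mu_j}g_j^2-p\mu_j\Big)=e^{-p\mu_j}\Big(1-\frac{2p\mu_j}{1-\mu_j}\Big)^{-1/2}=1+O(\mu_j^2).
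\]
So the exponentials of the partial sums of $q$ are bounded in $L^p$. By Fatou's lemma, $e^q\in L^p$. Uniform integrability and the same computation with $p=1$ give $\E[e^q]=D$.
\end{proof}

\end{document}
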